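\documentclass{amsproc}
\usepackage{amssymb,amsmath}
\usepackage[matrix,arrow,cmtip]{xy}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{addendum}[equation]{Addendum}
\newtheorem*{unques}{Question}

\newcommand{\TC}{\operatorname{TC}}
\newcommand{\TCr}{\operatorname{TC}^{\mathrm{ref}}}
\newcommand{\KSel}{K^{\mathrm{Sel}}}
\newcommand{\LK}{L_{K(1)}}
\newcommand{\Mot}{\operatorname{Mot}}
\newcommand{\Cyc}{\operatorname{Cyc}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\can}{\operatorname{can}}
\newcommand{\Tel}{\mathrm{Tel}}
\newcommand{\colim}{\operatornamewithlimits{colim}}
\newcommand{\on}{\ \mathrm{on}\ }
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zp}{\mathbb{Z}_p}
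\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\xto}{\xrightarrow}

\begin{document}

\title[Refined topological cyclic homology]{On the refined topological
cyclic homology\\ of schemes over a local field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

After $p$-completion, topological cyclic homology does not distinguish
a scheme from its formal completion along $p$, and it vanishes on
every $\Q$-algebra. For this reason, the theorems that compute
$K$-theory by means of the cyclotomic trace concern schemes that are
either henselian along $p$ or proper over such a base~\cite{gh,cmm}.
To reach a local field $K$, Hesselholt and Madsen~\cite{hm} introduced
a version $\TC(V|K)$ of the theory with logarithmic poles along the
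closed point of the valuation ring $V$. Hesselholt~\cite{h} then
proved that $\TC(\bar{V}|\bar{K})$ is the $p$-adic $K$-theory of the
algebraic closure. In this paper we show that one modification of
$\TC$, which uses neither poles nor an integral model, removes both
restrictions. The modification is the universal one that makes $\TC$
commute with filtered colimits. We prove that on regular $V$-schemes,
and in particular on all smooth varieties over $K$ and $\bar{K}$, the
resulting theory is \'{e}tale $K$-theory in Clausen's Selmer form.

Let $p$ be any prime and let $R$ be a commutative ring. By an
$R$-linear category we mean a small idempotent-complete $R$-linear
stable $\infty$-category. A localizing invariant of such categories is
called finitary if it preserves filtered colimits. Thus $K$-theory is
finitary and $\TC$ is not. Efimov's rigidity theorem~\cite{e} implies
that among the finitary localizing invariants that map to $\TC$ there
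is a terminal one, the refined topological cyclic homology of Efimov
and Scholze. The cyclotomic trace factors as
$$K(\cC) \to \TCr(\cC/R) \xto{\gamma} \TC(\cC).$$
We evaluate these invariants on a ring or a scheme through its
category of perfect complexes, and we indicate $p$-completion by the
coefficients $\Zp$. Our first result says that the fiber of $\gamma$
is always $v_1$-periodic.

\begin{bigthm}\label{square}For every commutative ring $R$ and every
$R$-linear category $\cC$, the square
$$\xymatrix{
{\TCr(\cC/R;\Zp)} \ar[r] \ar[d]^{\gamma} &
{\LK\TCr(\cC/R)} \ar[d]^{\gamma} \\
{\TC(\cC;\Zp)} \ar[r] &
{\LK\TC(\cC)}
}$$
is cartesian. In particular, if $p$ is invertible in $\cC$, then
$\TCr(\cC/R;\Zp)$ is $K(1)$-local.
\end{bigthm}

This should be compared with the definition
$$\KSel(\cC;\Zp) = \LK K(\cC) \times_{\LK\TC(\cC)} \TC(\cC;\Zp)$$
of Selmer $K$-theory~\cite{c}. Clausen and Mathew~\cite{cm} have shown
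that, on schemes, $\KSel$ agrees with the \'{e}tale sheafification of
$K$-theory in degrees $\geq -1$. By Thm.~\ref{square}, the refined
trace extends to a natural map
$$\sigma \colon \KSel(\cC;\Zp) \to \TCr(\cC/R;\Zp).$$

Now let $V$ be a ring that is henselian along $p$ and for which
$K = V[1/p]$ is a field, necessarily of characteristic zero. The
valuation ring of a local field, of its algebraic closure, and of the
completion of the latter are all examples. We call a $K$-scheme a
local complete intersection if it is covered by spectra of quotients
of regular noetherian $K$-algebras by regular sequences. The following
is the main result.

\begin{bigthm}\label{main}Let $X$ be a quasi-compact and
quasi-separated $V$-scheme whose generic fiber is a local complete
intersection. Then
$$\sigma \colon \KSel(X;\Zp) \to \TCr(X/V;\Zp)$$
is an equivalence. In particular, if $X$ is a $K$-scheme, then the
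refined trace exhibits $\TCr(X/V;\Zp)$ as the $K(1)$-localization of
$K(X)$.
\end{bigthm}

The scheme $X$ need not be proper, flat, or of finite type, and there
is no condition on its special fiber. For $X = \Spec\bar{K}$, the
theorem and Suslin's calculation~\cite{s} show that
$\TCr(\bar{K}/V;\Zp)$ is $p$-complete periodic complex $K$-theory,
whose connective cover is the spectrum $\TC(\bar{V}|\bar{K};\Zp)$
of~\cite{h}. There is also a version over $\Z$, which gives, for
instance, $\TCr(\Q/\Z;\Zp) \simeq \LK K(\Q_p)$; see
Addendum~\ref{integers}. Combining Thm.~\ref{main} with the
Lichtenbaum-Quillen theorem, we find that trace methods compute
$K$-theory without any hypothesis of properness.

\begin{bigthm}\label{lq}Let $V$ be a complete discrete valuation ring
of mixed characteristic $(0,p)$ with perfect residue field. Let $X$ be
a $V$-scheme of finite type whose fibers have dimension at most $n$
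and whose generic fiber is a local complete intersection. Then the
refined trace
$$K_q(X,\Z/p^r) \to \TCr_q(X/V,\Z/p^r)$$
is an isomorphism, for all $q > n$ and $r \geq 1$.
\end{bigthm}

The corresponding statement for $\TC$ is false already for
$\Spec K$, where the target is zero. Refined invariants have
previously been studied from the side of $p$-adic Hodge theory. Meyer
and Wagner~\cite{mw} computed a refined negative cyclic homology of
$\Q$, Efimov~\cite{e} made computations in characteristic zero, and
Matsumoto~\cite{m2}, following a lecture of Scholze, attached de~Rham
Galois representations to smooth and proper $K$-linear categories by
means of $\LK\TCr$. In these last works $\LK\TCr$ is regarded as the
\'{e}tale realization of a smooth and proper category.
Thms.~\ref{square} and~\ref{main} identify $\TCr$ itself, and do so
for schemes that are neither smooth nor proper.

Our method has limits. If a $K$-scheme of finite type is not a local
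complete intersection, we prove only that $\sigma$ is split injective;
see Addendum~\ref{split}. We also do not answer the following
question. For smooth and proper categories it is closely related to
the non-commutative crystalline comparison conjecture
of~\cite[Conj.~1.4]{m1}, which grew out of work of Petrov and
Vologodsky.

\begin{unques}Is $\sigma$ an equivalence for every $V$-linear
category?
\end{unques}

Sect.~\ref{refined} constructs the refined trace in the form that we
need. In Sect.~\ref{periodicity} we show that $\TC$ modulo $(p,v_1)$
is finitary and deduce Thm.~\ref{square}. In Sect.~\ref{finite} we
show that refinement does not change $\TC$ of a finite algebra. This
settles Thm.~\ref{main} for finite extensions of $K$, and
Sect.~\ref{schemes} passes from there to schemes.

\section{The refined trace}\label{refined}

\subsection{}The material of this section is due in substance to
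Efimov and Scholze. We include proofs, since we use a definition that
is adapted to our arguments.

Let $U$ be the universal finitary localizing invariant of $R$-linear
categories, and let $\Mot_R$ be its target~\cite{bgt,hss}. It is a
presentably symmetric monoidal stable $\infty$-category, the functor
$U$ is symmetric monoidal, and the objects $U(\cC)$ generate $\Mot_R$
under colimits and shifts. The unit $\one$ is compact. Writing $\map$
for mapping spectra and $\Gamma(M) = \map(\one,M)$, one has
$$\Gamma(U(\cC)) = K(\cC),$$
the non-connective $K$-theory spectrum. A map $f \colon M \to N$ in
$\Mot_R$ is \emph{trace-class} if there are an object $Z$ and maps
$$e \colon M \otimes Z \to \one, \qquad c \colon \one \to Z \otimes N$$
such that $f \simeq (e \otimes N) \circ (M \otimes c)$. We call a
motive \emph{basic} if it is the colimit of a sequence
$M_0 \to M_1 \to \cdots$ of trace-class maps. Efimov's
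theorem~\cite[Thm.~1.3]{e} states that $\Mot_R$ is rigid. We use two
consequences: the basic motives generate $\Mot_R$ under colimits, and
$P \mapsto \Gamma(P \otimes -)$ is an equivalence from $\Mot_R$ to the
$\infty$-category of colimit-preserving functors from $\Mot_R$ to
spectra.

\subsection{}Let $\T$ be the circle group. Following~\cite{ns}, we let
$\Cyc$ be the $\infty$-category of spectra $X$ with a $\T$-action and
a map $\varphi \colon X \to X^{tC_p}$ that is equivariant for the
isomorphism $\T \simeq \T/C_p$. We do not assume that $X$ is bounded
below. Colimits in $\Cyc$ are formed on underlying spectra, and
$\TC(X) = \map(\Sph,X)$ is the fiber of
$$\can - \varphi^{h\T} \colon X^{h\T} \to (X^{tC_p})^{h(\T/C_p)}.$$
If $X$ is bounded below, then the $p$-completion of $\TC(X)$ is the
usual $p$-adic topological cyclic homology.

Topological Hochschild homology is a symmetric monoidal finitary
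localizing invariant with values in the $\infty$-category $\Cyc_R$ of
$T(R)$-modules in $\Cyc$; see~\cite{amn}. It therefore defines a
symmetric monoidal colimit-preserving functor
$$T \colon \Mot_R \to \Cyc_R,$$
and we abbreviate $\TC(T(M))$ to $\TC(M)$. Let $\cT_R$ be the value at
$T(R)$ of the right adjoint of $T$. It is a commutative algebra in
$\Mot_R$, and we define
$$\TCr(M/R) = \Gamma(\cT_R \otimes M).$$
This functor preserves colimits. The unit $\one \to \cT_R$ induces the
refined trace. The map $\gamma$ is given by applying $T$ and composing
with the counit $\epsilon \colon T(\cT_R) \to T(R)$.

\begin{lemma}\label{filler}If $f \colon M \to N$ is trace-class, then
there is a map $\delta$ that makes the following diagram commute up to
homotopy.
$$\xymatrix{
{\TCr(M/R)} \ar[r]^{f} \ar[d]_{\gamma} &
{\TCr(N/R)} \ar[d]^{\gamma} \\
{\TC(M)} \ar[r]^{f} \ar[ur]^{\delta} &
{\TC(N)}
}$$
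In particular, if $M = \colim M_n$ is basic, then
$\TCr(M/R) \simeq \colim \TC(M_n)$.
\end{lemma}

\begin{proof}Choose $Z$, $e$, and $c$ as above, and let $\delta$ be
the composite
$$\map(T(R),T(M)) \to \map(T(Z),T(R)) \simeq \map(Z,\cT_R) \to
\Gamma(\cT_R \otimes N).$$
Here the first map takes $x$ to $x' = T(e) \circ (x \otimes T(Z))$,
the equivalence takes $x'$ to its adjoint $g$, and the last map takes
$g$ to $(g \otimes N) \circ c$. Since $\epsilon \circ T(g) \simeq x'$,
we have
$$\gamma(\delta(x)) \simeq (x' \otimes T(N)) \circ T(c) \simeq
T(f) \circ x.$$
If $x = \gamma(y)$ with $y \colon \one \to \cT_R \otimes M$, then
$g \simeq (\cT_R \otimes e) \circ (y \otimes Z)$, and so
$\delta(x) \simeq (\cT_R \otimes f) \circ y$. These homotopies are
natural in $x$ and $y$.
\end{proof}

We next verify that $\TCr$ has the universal property by which it was
described in the introduction.

\begin{prop}\label{universal}Let $G$ be a colimit-preserving functor
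from $\Mot_R$ to spectra. Then composition with $\gamma$ is an
equivalence
$$\map(G,\TCr(-/R)) \xto{\sim} \map(G,\TC).$$
\end{prop}

\begin{proof}We write $G = \Gamma(P \otimes -)$. Both sides take
colimits in $P$ to limits, so we may assume that $P = \colim P_n$ is
basic. Let $P_n^{\vee}$ be the internal mapping object from $P_n$ to
$\one$. The transition maps are given by maps
$c_n \colon \one \to P_n^{\vee} \otimes P_{n+1}$, and these provide an
inverse, in the colimit over $n$, to the natural maps
$\Gamma(P_n \otimes M) \to \map(P_n^{\vee},M)$. By the Yoneda lemma,
we get $\map(G,H) \simeq \lim H(P_n^{\vee})$, for every exact functor
$H$. The maps $P_{n+1}^{\vee} \to P_n^{\vee}$ are trace-class, with
$Z = P_{n+1}$. Hence Lemma~\ref{filler} shows that $\gamma$ induces a
pro-isomorphism on the homotopy groups of the two towers, and
therefore an equivalence of their limits.
\end{proof}

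\begin{lemma}\label{basechange}Let $R \to R'$ be a ring map that is an
equivalence after derived reduction modulo $p$. Then for all $M$ in
$\Mot_R$,
$$\TCr(M/R;\Zp) \xto{\sim} \TCr((M \otimes_R R')/R';\Zp).$$
\end{lemma}

\begin{proof}The map is furnished by Prop.~\ref{universal}, or
directly by the map $\cT_R \otimes_R R' \to \cT_{R'}$ adjoint to the
base change of $\epsilon$. Modulo $p$, both sides preserve colimits,
so we may assume that $M = \colim M_n$ is basic. Extension of scalars
is symmetric monoidal and so preserves trace-class maps. By
Lemma~\ref{filler}, it is enough to see that
$T(M_n) \to T(M_n) \otimes_{T(R)} T(R')$ is an equivalence modulo
$p$. This holds because $T(R) \to T(R')$ is one.
\end{proof}

\section{Periodicity}\label{periodicity}

\subsection{}We now prove Thm.~\ref{square}. Let
$v \colon \Sigma^d\Sph/p \to \Sph/p$ be the Adams map, let $Q$ be its
cofiber, and let $\Tel = \colim_m \Sigma^{-md}\Sph/p$ be its
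telescope. For every spectrum $Y$, one has
$(\LK Y)/p \simeq Y \otimes \Tel$; see~\cite{b}. In particular,
$Y \otimes \Tel$ is $K(1)$-local, and it vanishes if and only if
$\LK Y$ does. Moreover, if $Y \otimes Q \simeq 0$, then
$Y/p \simeq Y \otimes \Tel$, so the $p$-completion of $Y$ is
$K(1)$-local.

Let $\mathbb{C}(i)$ be the character of $\T$ of weight $i$. For a
representation $\lambda$, we write
$a_{\lambda} \colon S^{-\lambda} \to S^0$ for the dual of the
inclusion $S^0 \to S^{\lambda}$. Its cofiber is the dual of
$S(\lambda)_+$, where $S(\lambda)$ is the unit sphere.

\begin{lemma}\label{euler}There is an integer $k \geq 1$ such that,
with $\mu = \mathbb{C}(p)^{\oplus k}$, the $\T$-equivariant map
$$a_{\mu} \colon S^{-\mu} \otimes X \otimes Q \to X \otimes Q$$
admits a null-homotopy that is natural in $X \in \Cyc_{\Z}$.
\end{lemma}

\begin{proof}Consider the spectra $B$, with trivial $\T$-action, for
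which $a_{\mu} \otimes B$ is equivariantly null for some $k$. They
form a thick subcategory, since in a cofibration sequence the sum of
the exponents of the outer terms is an exponent for the middle term.
This subcategory contains $H\Fp$. Indeed, under the Thom isomorphism,
$a_{\mathbb{C}(p)} \otimes H\Fp$ is multiplication by
$c_1(\mathbb{C}(p)) = p \cdot c_1(\mathbb{C}(1)) = 0$. Hence it
contains every spectrum whose total homotopy is a finite $p$-group. By
the calculations of B\"{o}kstedt and Madsen~\cite{bm}, for $p$ odd,
and of Rognes~\cite{r}, for $p = 2$, the spectrum
$B = \TC(\Z) \otimes Q$ has this property.

The ring map $\TC(\Z) \to T(\Z)^{h\T}$ makes $X$ a module, in spectra
with $\T$-action, over $\TC(\Z)$ with the trivial action. Therefore
$X \otimes Q$ is a natural retract of $B \otimes X$, and a
null-homotopy of $a_{\mu} \otimes B$ gives the required one.
\end{proof}

Clausen, Mathew, and Morrow~\cite[Thm.~2.7]{cmm} proved that $\TC/p$
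preserves colimits of connective cyclotomic spectra. The next result
trades the connectivity for a further reduction modulo $v_1$. The use
of Euler classes to suppress the Frobenius is modeled on their
argument.

\begin{prop}\label{finitary}The functor
$X \mapsto \TC(X) \otimes Q$ from $\Cyc_{\Z}$ to spectra preserves all
colimits.
\end{prop}

\begin{proof}Let $k$ and $\mu$ be as in Lemma~\ref{euler}, and let
$\lambda = \mathbb{C}(1)^{\oplus k}$. We put $Y = X \otimes Q$ and
$Y' = S^{-\lambda} \otimes Y$, and consider the cofibration sequence
$$Y' \xto{a_{\lambda}} Y \to F(S(\lambda)_+,Y).$$
The sphere $S(\lambda)$ is a finite free $\T$-CW-complex. Hence
$F(S(\lambda)_+,Y)^{h\T}$ preserves colimits as a functor of $X$, and
$a_{\lambda}$ induces an equivalence $(Y')^{tC_p} \simeq Y^{tC_p}$.

The isomorphism $\T \simeq \T/C_p$ identifies $\lambda$ with $\mu$, so
there is a natural commutative diagram of equivariant maps
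$$\xymatrix{
{S^{-\lambda} \otimes Y} \ar[r]^-{a_{\lambda}} \ar[d]^{\varphi} &
{Y} \ar[d]^{\varphi} \\
{S^{-\mu} \otimes Y^{tC_p}} \ar[r]^-{a_{\mu}} &
{Y^{tC_p}.}
}$$
Since $C_p$ acts trivially on $\mu$, the lower map is obtained by
applying $(-)^{tC_p}$ to the map of Lemma~\ref{euler}. It is therefore
naturally null, and so is $\varphi \circ a_{\lambda}$. It follows that
the restriction of $\can - \varphi^{h\T}$ to $(Y')^{h\T}$ is naturally
identified with
$$\can \colon (Y')^{h\T} \to ((Y')^{tC_p})^{h(\T/C_p)}.$$
The fiber of this map is $W^{h(\T/C_p)}$, where $W = (Y')_{hC_p}$. We
thus obtain a natural cofibration sequence
$$W^{h(\T/C_p)} \to \TC(X) \otimes Q \to F(S(\lambda)_+,Y)^{h\T},$$
and it remains to treat the left-hand term. By Lemma~\ref{euler}, the
map $a_{\mu} \colon S^{-\mu} \otimes W \to W$ is naturally null. So
$W$ is a natural $\T/C_p$-equivariant retract of $F(S(\mu)_+,W)$. As
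$S(\mu)$ is a finite free $\T/C_p$-CW-complex and $W$ preserves
colimits in $X$, so does $W^{h(\T/C_p)}$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{square}]By Prop.~\ref{finitary}, the
map
$$\gamma \colon \TCr(M/R) \otimes Q \to \TC(M) \otimes Q$$
is a transformation between colimit-preserving functors on $\Mot_R$.
By Lemma~\ref{filler} it is an equivalence when $M$ is basic, and
hence it is an equivalence for all $M$. So the $p$-completed fiber of
$\gamma$ is $K(1)$-local, which is to say that the square is
cartesian. If $p$ is invertible in $\cC$, then $T(\cC)/p \simeq 0$,
and the lower row vanishes.
\end{proof}

\section{Finite algebras}\label{finite}

\subsection{}The ring of integers in a ramified extension of $K$ is
not smooth over $V$, and the identity map of its motive need not be
trace-class. We show in this section that its topological cyclic
homology is nevertheless unchanged by refinement.

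By an algebra we mean an $\mathbb{E}_1$-algebra in the derived
$\infty$-category of $R$. An algebra $A$ is proper if it is perfect as
an $R$-module, and smooth if it is perfect as an $A$-$A$-bimodule. The
next lemma is a form of Efimov's observation that proper categories
are nuclear~\cite{e}.

\begin{lemma}\label{traceclass}Let $f \colon S \to A$ be a map from a
smooth algebra to a proper algebra. Then $U(f) \colon U(S) \to U(A)$
is trace-class.
\end{lemma}

\begin{proof}We let $\Perf(S)$ denote perfect right modules. Since $S$
is smooth, the left $S$-module $A = S \otimes_S A$ lies in the thick
subcategory generated by $S \otimes_R A$. As $A$ is proper, this shows
that $A$ is a perfect left $S$-module. Let
$\mathcal{Z} \subset \Perf(S^{\mathrm{op}})$ be the thick subcategory
that it generates. The objects of $\mathcal{Z}$ are perfect over $R$,
so $(P,N) \mapsto P \otimes_S N$ defines a functor
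$$e \colon \Perf(S) \otimes_R \mathcal{Z} \to \Perf(R).$$
The category $\mathcal{Z} \otimes_R \Perf(A)$ is the thick subcategory
of $S$-$A$-bimodules generated by $A \otimes_R A$. For an object $c$
of this category, the functor
$(e \otimes \mathrm{id}) \circ (\mathrm{id} \otimes c)$ takes $P$ to
$P \otimes_S c$. It therefore suffices to show that the bimodule $A$
belongs to $\mathcal{Z} \otimes_R \Perf(A)$.

Let $B_n$ be the $n$-skeleton of the bar resolution
$A \otimes_R A^{\otimes \bullet} \otimes_R A$ of $A$. It is a finite
extension of bimodules $A \otimes_R P \otimes_R A$ with $P$ perfect
over $R$, and so belongs to $\mathcal{Z} \otimes_R \Perf(A)$. On the
other hand, $A$ is a compact $S$-$A$-bimodule, being obtained from the
perfect $S$-$S$-bimodule $S$ by extension of scalars. Since
$A \simeq \colim B_n$, it is a retract of some $B_n$.
\end{proof}

\begin{prop}\label{finitealgebra}If $A$ is a connective and proper
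$R$-algebra, then
$$\gamma \colon \TCr(A/R;\Zp) \to \TC(A;\Zp)$$
is an equivalence.
\end{prop}

\begin{proof}We write $A$ as a filtered colimit of connective algebras
$S_i$ with finitely many cells. These are
smooth~\cite[Prop.~2.14]{tv}. The homotopy groups modulo $p$ of both
$\TCr(A/R)$ and $\TC(A)$ are the colimits of the corresponding groups
for the $S_i$. For $\TCr$ this holds by construction, and for $\TC$ it
holds by~\cite[Thm.~2.7]{cmm}, since the $T(S_i)$ are connective.
Lemmas~\ref{traceclass} and~\ref{filler} give maps
$$\delta_i \colon \TC_*(S_i,\Z/p) \to \TCr_*(A/R,\Z/p)$$
such that $\gamma \circ \delta_i$ and $\delta_i \circ \gamma$ are
induced by $S_i \to A$. The first identity shows that $\gamma$ is
surjective for $A$. If $x$ is in its kernel, then for $i$ large, $x$
is the image of a class $x_i \in \TCr_*(S_i/R,\Z/p)$ with
$\gamma(x_i) = 0$. The second identity gives
$x = \delta_i(\gamma(x_i)) = 0$.
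\end{proof}

\section{Schemes}\label{schemes}

\subsection{}From now on $V$ is henselian along $p$ and $K = V[1/p]$
is a field. For a $V$-linear category $\cC$, we put
$$E(\cC) = \Tel \otimes \Gamma((\cT_V/\one) \otimes U(\cC)).$$
This is a finitary localizing invariant with $K(1)$-local values. By
Thm.~\ref{square}, the cofiber of $\sigma$ is the cofiber of
$\LK K(\cC) \to \LK\TCr(\cC/V)$, and its reduction modulo $p$ is
$E(\cC)$. So Thm.~\ref{main} is the statement that $E(X) \simeq 0$.

\begin{lemma}\label{properties}The invariant $E$ has the following
properties.

{\rm(i)} The map $E(\cC) \to E(\cC \otimes_V K)$ is an equivalence.

{\rm(ii)} If $\cC$ is $K$-linear, and if $B = \bigoplus_{w \geq 0} B_w$
is a differential graded $K$-algebra with a weight grading such that
$B_0 = K$, then $E(\cC) \simeq E(\cC \otimes_K B)$.

{\rm(iii)} If $\cC$ is $K$-linear, and if
$E(\cC \otimes_K K') \simeq 0$ for some finite Galois extension
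$K'/K$, then $E(\cC) \simeq 0$.

{\rm(iv)} For every finite extension $K'/K$, one has
$E(K') \simeq 0$.
\end{lemma}

\begin{proof}For a motive $P$, let
$E_P(\cC) = \Tel \otimes \Gamma(P \otimes U(\cC))$. The motives $P$
such that $E_P$ inverts a given functor form a localizing
subcategory. Hence, to show that $E$ inverts it, it suffices to treat
$P = U(\mathcal{A})$, where
$E_P(\cC) = \Tel \otimes K(\mathcal{A} \otimes_V \cC)$. In this way,
(i) follows from the theorem of Bhatt, Clausen, and
Mathew~\cite[Sect.~2]{bcm} that
$\LK K(\mathcal{D}) \simeq \LK K(\mathcal{D}[1/p])$, for every
$\Z$-linear category $\mathcal{D}$. Similarly, Tabuada's
theorem~\cite[Thm.~1.2]{t} that
$K(\mathcal{D})/p \simeq K(\mathcal{D}[t])/p$, for every $K$-linear
category $\mathcal{D}$, shows that $E(\cC) \simeq E(\cC[t])$, for all
$K$-linear $\cC$. This implies~(ii), because the map $B \to B[t]$ that
multiplies $B_w$ by $t^w$ specializes to the identity at $t = 1$ and
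to the projection onto $B_0$ at $t = 0$.

By~\cite[Sect.~5]{cmnn}, an additive invariant of $K$-linear
categories with $K(1)$-local values satisfies descent along finite
field extensions. So $E(\cC)$ is the totalization of the spectra
$E(\cC \otimes_K K' \otimes_K \cdots \otimes_K K')$. Each of them is a
finite sum of copies of $E(\cC \otimes_K K')$, and (iii) follows.

To prove~(iv), we multiply a primitive element of $K'$ by a power of
$p$ so that its minimal polynomial lifts to a monic $f \in V[x]$. Then
$A = V[x]/(f)$ is finite and free over $V$, and $A[1/p] = K'$. By~(i)
and Prop.~\ref{finitealgebra}, it suffices to show that
$\LK K(A) \to \LK\TC(A)$ is an equivalence. We recall the argument
from~\cite{bcm}. The ring $A$ is henselian along $p$, so
by~\cite[Thm.~A]{cmm}, the fibers of the cyclotomic trace for $A$ and
$A/pA$ agree modulo $p$. The latter fiber is a module over $K(\Fp)$,
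which is $K(1)$-acyclic.
\end{proof}

\subsection{}We first extend the vanishing of $E$ to smooth varieties.
We shall use the following K\"{u}nneth formula. If $Y$ is smooth and
projective over $\bar{K}$, then the external product
\begin{equation}\label{kunneth}
K(Y) \otimes_{K(\bar{K})} K(Y) \to K(Y \times_{\bar{K}} Y)
\end{equation}
is a $K(1)$-local equivalence. This is well known. By Thomason's
descent theorem~\cite{th} and the rigidity theorem of Gabber and
Suslin~\cite{g,s}, $\LK K$ of a smooth $\bar{K}$-variety is its
$p$-completed \'{e}tale hypercohomology with constant coefficients
$\LK K(\bar{K})$. The cohomological dimension being finite, the claim
reduces to the K\"{u}nneth formula for \'{e}tale cohomology with
coefficients in $\Fp$.

\begin{prop}\label{projective}If $Y$ is smooth and projective over
$K$, then $E(Y) \simeq 0$.
\end{prop}

\begin{proof}Let $M = U(Y_{\bar{K}}) \in \Mot_{\bar{K}}$. This motive
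is dualizable and self-dual, and in particular compact. We form the
cofibration sequence
$$\Gamma(M) \otimes_{K(\bar{K})} \one \to M \to N.$$
The spectrum $\map(M,N)$ is the cofiber of~\eqref{kunneth}. Therefore
$\map(M/p,N \otimes \Tel)$ vanishes, and the canonical map
$M/p \to M \otimes \Tel$ lifts to
$(\Gamma(M) \otimes \Tel) \otimes_{K(\bar{K})} \one$. The latter is a
filtered colimit of finite cell objects, that is, of objects built
from finitely many shifts of $\one$. Since $M/p$ and the finite cell
objects are compact, we conclude that for some $m$, the map $v^m$
factors as
\begin{equation}\label{factor}
M/p \to P \to \Sigma^{-md}M/p
\end{equation}
with $P$ a finite cell object.

For $K \subset K' \subset \bar{K}$, the mapping spectra between the
objects $\one$ and $U(Y_{K'})$ of $\Mot_{K'}$ are the $K$-theory
spectra of $K'$, $Y_{K'}$, and $(Y \times Y)_{K'}$. They commute with
filtered colimits in $K'$. Hence the object $P$ and the
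factorization~\eqref{factor} descend to $\Mot_{K'}$, for some finite
Galois extension $K'/K$.

The restriction of $E$ to $K'$-linear categories defines an exact
functor on $\Mot_{K'}$. It vanishes on $P$ by
Lemma~\ref{properties}~(iv), and so $v^m$ is null on
$E(Y_{K'}) \otimes \Sph/p$. But this map is also an equivalence, since
$\Tel \otimes Q \simeq 0$. Thus $E(Y_{K'})/p \simeq 0$. The homotopy
groups of $E(Y_{K'})$ are $p$-primary torsion, so
$E(Y_{K'}) \simeq 0$, and Lemma~\ref{properties}~(iii) completes the
proof.
\end{proof}

We write $E(Y \on Z)$ for the value of $E$ on the category
$\Perf(Y \on Z)$ of perfect complexes with support in a closed subset
$Z$. We use freely the localization and Zariski Mayer-Vietoris
sequences of~\cite{tt}, and the fact that for a noetherian affine $Y$,
the category $\Perf(Y \on Z)$ depends only on the completion of $Y$
along $Z$; see~\emph{op.~cit.}, Thm.~2.6.3. In particular, let $Y$ be
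smooth and affine over $K$, and let $x_1,\dots,x_c$ be functions that
cut out a smooth subscheme $S$ of codimension $c$. Since $S$ is
formally smooth, the completion of $Y$ along $S$ is $K$-isomorphic to
that of $S \times \mathbb{A}^c$ along $S \times 0$, by an isomorphism
that takes the $x_i$ to the coordinates. The use of this in the next
proof follows the construction of the Gysin triangle by Tabuada and
Van den Bergh~\cite{tvdb}.

\begin{prop}\label{smooth}If $Y$ is smooth, separated, and of finite
type over $K$, then $E(Y) \simeq 0$.
\end{prop}

\begin{proof}Let $\mathcal{N} = \Perf(\mathbb{P}^1_K \on 0)$. For
every $K$-linear category $\cC$, there is a cofibration sequence
$$E(\cC \otimes_K \mathcal{N}) \to
E(\cC \otimes_K \Perf(\mathbb{P}^1_K)) \to E(\cC[t]),$$
whose middle term is $E(\cC) \oplus E(\cC)$ and whose right-hand term
is $E(\cC)$. So if $E(\cC)$ vanishes, then so does
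$E(\cC \otimes_K \mathcal{N})$.

We argue by induction on the dimension of $Y$. Let $S \subset Y$ be
smooth, closed, and nowhere dense. On every sufficiently small affine
open, $\Perf(Y \on S)$ is of the form
$\Perf(S) \otimes_K \mathcal{N}^{\otimes c}$. Hence
$E(Y \on S) \simeq 0$ by the inductive hypothesis and Mayer-Vietoris.
An arbitrary nowhere dense closed subset $Z$ has a stratification by
smooth subschemes, so the localization sequence gives
$E(Y \on Z) \simeq 0$. It follows that $E(Y)$ is unchanged when $Y$ is
replaced by a dense open subscheme. By resolution of
singularities~\cite{hi}, $Y$ has a dense open subscheme in common with
a smooth projective scheme of the same dimension, to which
Prop.~\ref{projective} applies.
\end{proof}

\subsection{}We turn to singular schemes. Since $E$ involves
$K$-theory with coefficients in non-connective categories, we cannot
appeal to the usual invariance under nilpotent extensions. Instead we
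reduce to monomial equations, which admit a grading.

\begin{lemma}\label{monomial}Let $Y$ be smooth, separated, and of
finite type over $K$, and let $x_1,\dots,x_s$ be functions on $Y$ of
which any $c$ cut out a smooth, possibly empty, subscheme of
codimension $c$. Let $D \subset Y$ be defined by
$x_1^{a_1} \cdots x_s^{a_s} = 0$, where $a_i \geq 1$. Then
$E(D) \simeq 0$.
\end{lemma}

\begin{proof}We use induction on $s$, the scheme $D$ being empty for
$s = 0$. We may assume that $Y$ is affine. Let $S$ be the common zero
locus of all the $x_i$. The complement $D \smallsetminus S$ is covered
by the open sets on which one of the $x_i$ is invertible, and the
inductive hypothesis applies to these and to their intersections.
Hence $E(D) \simeq E(D \on S)$.

The same applies to the subscheme $D_0 \subset S \times \mathbb{A}^s$
defined by the same monomial in the coordinates. The completions of
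$D$ and $D_0$ along $S$ are isomorphic, and therefore
$$E(D) \simeq E(D \on S) \simeq E(D_0 \on S) \simeq E(D_0).$$
Finally, $D_0$ is the product of $S$ and the spectrum of a graded
$K$-algebra. So $E(D_0) \simeq E(S) \simeq 0$ by
Lemma~\ref{properties}~(ii) and Prop.~\ref{smooth}.
\end{proof}

\begin{prop}\label{koszul}Let $Y$ be smooth and affine over $K$, and
let $Z$ be the derived zero locus of functions $f_1,\dots,f_r$ on $Y$,
that is, the spectrum of their Koszul algebra. Then $E(Z) \simeq 0$.
\end{prop}

\begin{proof}We may assume that $Y$ is connected. If all the $f_i$ are
zero, then the Koszul algebra is the tensor product of
$\mathcal{O}(Y)$ and an exterior algebra, and we conclude by
Lemma~\ref{properties}~(ii) and Prop.~\ref{smooth}. Otherwise,
by~\cite{hi}, there is a projective birational map
$\pi \colon Y' \to Y$ with $Y'$ smooth such that the $f_i$ generate
the ideal of a divisor on $Y'$ whose support has simple normal
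crossings. The functors $\pi^*$ and $\pi_*$ between $\Perf(Y)$ and
$\Perf(Y')$ are $\Perf(Y)$-linear, and $\pi_* \circ \pi^*$ is the
identity, since $R\pi_*\mathcal{O}_{Y'} \simeq \mathcal{O}_Y$.
Tensoring over $\Perf(Y)$ with $\Perf(Z)$, we find that $E(Z)$ is a
retract of $E(Z')$, where $Z'$ is the derived zero locus of the $f_i$
on $Y'$.

On a sufficiently small affine open in $Y'$, one of the functions, say
$f_1$, divides all the others and is a unit times a monomial as in
Lemma~\ref{monomial}. After a linear change of the Koszul generators,
we may replace $(f_1,\dots,f_r)$ by $(f_1,0,\dots,0)$. The Koszul
algebra is then equivalent to the tensor product of
$\mathcal{O}/(f_1)$ and an exterior algebra, and $E$ vanishes on it by
Lemmas~\ref{properties}~(ii) and~\ref{monomial}. Hence
$E(Z') \simeq 0$ by Mayer-Vietoris.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{main}]By Lemma~\ref{properties}~(i),
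we may replace $X$ by its generic fiber. The class of spectra of
quotients of regular noetherian $K$-algebras by regular sequences is
stable under passage to principal open subschemes. So by
Mayer-Vietoris, we may assume that $X = \Spec B/(f_1,\dots,f_r)$ is in
this class. By Popescu's theorem~\cite{p}, $B$ is a filtered colimit
of smooth $K$-algebras $B_{\alpha}$, and we may assume that the $f_i$
are defined compatibly in all of them. Since the sequence is regular,
$B/(f_1,\dots,f_r)$ is the colimit of the Koszul algebras over the
$B_{\alpha}$. As $E$ is finitary, Prop.~\ref{koszul} shows that
$E(X) \simeq 0$. The last statement of the theorem holds because
$\KSel(X;\Zp) = \LK K(X)$ when $p$ is invertible on $X$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{lq}]We use the following form of the
Lichtenbaum-Quillen theorem~\cite[Thms.~1.1 and~1.2]{cm}. Let $X$ be
quasi-compact, quasi-separated, and of finite Krull dimension. Let $d$
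be an upper bound for the virtual $p$-cohomological dimensions of its
residue fields of characteristic different from $p$, and for the
numbers $1 + \log_p[k:k^p]$ attached to its residue fields $k$ of
characteristic $p$. Then $K_q(X) \to \KSel_q(X)$ is a $p$-local
isomorphism, for $q \geq \max\{d-2,0\}$. In our situation $K$ has
$p$-cohomological dimension at most $2$, so we may take $d = n+2$.
With $\Z/p^r$-coefficients, we get an isomorphism for $q > n$, and the
theorem follows from Thm.~\ref{main}.
\end{proof}

\subsection{}We end with the two supplements that were announced in
the introduction.

\begin{addendum}\label{integers}Let $X$ be a quasi-compact and
quasi-separated scheme such that $X \otimes \Q_p$ is a local complete
intersection. Then there is a natural equivalence
$$\TCr(X/\Z;\Zp) \simeq \KSel(X \otimes \Zp;\Zp).$$
\end{addendum}

\begin{proof}Apply Lemma~\ref{basechange} to $\Z \to \Zp$ and
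Thm.~\ref{main} to $V = \Zp$.
\end{proof}

\begin{addendum}\label{split}For every separated $K$-scheme $X$ of
finite type, with arbitrary singularities, the map
$\sigma \colon \LK K(X) \to \TCr(X/V;\Zp)$ admits a natural
retraction.
\end{addendum}

\begin{proof}For a presheaf of spectra $F$ on these schemes, let $aF$
be the $p$-completion of its cdh-sheafification. Modulo $p$,
$K$-theory agrees here with homotopy $K$-theory, which satisfies
cdh-descent~\cite{ha}. Hence $\LK K \simeq a\LK K$. By resolution of
singularities, every scheme in question has a cdh-covering by smooth
schemes, so Prop.~\ref{smooth} shows that the homotopy cdh-sheaves of
$E$ vanish. Since cdh-sheaves on these schemes are
hypercomplete~\cite{vo}, the sheafification of $E$ is zero. Therefore
$a\sigma$ is an equivalence, and
$$\TCr(-/V;\Zp) \to a\TCr(-/V;\Zp) \xleftarrow{\sim} \LK K$$
is the desired retraction.
\end{proof}

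\end{document}
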